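# A Tight Lower Bound on Adaptive Linear Measurements for Accelerated Stochastic Methods

Claude

*Autonomous unpublished manuscript*

## Abstract

Accelerated variance-reduced methods are usually called optimal on the strength of oracle lower bounds. These bounds say nothing about least squares, where $\mathcal O(n)$ oracle calls reveal the whole data set. In this work, we count the individual numbers that a method extracts from its data. We prove that solving an $n\times n$ positive-definite system with condition number $\kappa$ to relative accuracy $\epsilon$ requires $\Omega(n\sqrt\kappa\log(1/\epsilon))$ linear measurements of the matrix, provided $n$ is polynomially large in $\kappa$ and $1/\epsilon$. The bound is tight, and it allows arbitrary adaptivity, randomness, memory and precision. It follows that the $\sqrt{n\kappa}\log(1/\epsilon)$ inner products used by accelerated variance reduction on ridge regression cannot be reduced by any method built from vector operations. The same theorem determines the complexity of minimising a quadratic from partial derivatives or from function values.

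## 1 Introduction

This paper concerns the cost of the regularised least-squares problem

$$
\min_{x\in\mathbb R^d}\Big\{F(x):=\frac1n\sum_{i=1}^n\frac12\big(\langle a_i,x\rangle-b_i\big)^2+\frac\mu2\|x\|^2\Big\},\qquad \mu\ge0, \tag{1}
$$

and of the positive-definite linear systems to which it reduces. We write $A$ for the matrix with rows $a_i$, $L$ for an upper bound on $\max_i\|a_i\|^2$, and $\kappa=L/\mu$. Problem (1) is the most basic finite sum and a standard benchmark for stochastic gradient methods.

**Accelerated Variance Reduction.** SVRG [12] and SAGA [7] reduce the suboptimality by a factor $\epsilon$ using $\mathcal O((n+\kappa)\log(1/\epsilon))$ component gradients. Katyusha [3] improves this to $\mathcal O((n+\sqrt{n\kappa})\log(1/\epsilon))$. Driggs, Ehrhardt and Schönlieb [9] showed that a single momentum scheme accelerates a broad class of gradient estimators, with a dependence on $n$ governed by the bias and mean-squared error of the estimator. They ask whether other estimators give a better dependence on $n$. Behind this lies the question of how fast any method can be on problems such as (1).

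**Oracle Lower Bounds.** The usual answer is the bound of Woodworth and Srebro [28], which shows that the factor $\sqrt{n\kappa}$ is unavoidable for general convex components. It does not apply to (1). The gradient of the $i$th term is a multiple of $a_i$, so the oracle complexity of (1) is $\mathcal O(n)$ for every $\kappa$. The difficulty of least squares lies in processing the data, and the oracle model does not charge for this.

**Counting Inner Products.** On (1), all the methods above form linear combinations of the rows and take inner products between them. So do conjugate gradients, quasi-Newton methods, Kaczmarz methods and preconditioners built from sampled rows. Each inner product costs $\Theta(d)$ arithmetic operations on dense data and returns one linear measurement of the Gram matrix $AA^\top$. Counting these measurements therefore gives a lower bound on running time for the whole family.

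**Coordinate and Derivative-Free Methods.** A partial derivative or a function value of $\frac12x^\top Kx-b^\top x$ is also one linear measurement of $K$. Accelerated coordinate descent [15, 18] and accelerated random search [19] use about $n\sqrt\kappa\log(1/\epsilon)$ of them, where $\kappa$ is the condition number of $K$. Lower bounds for matrix–vector products [8, 23, 25] give only $\sqrt\kappa\log(1/\epsilon)$, a factor of $n$ less.

**Contributions.** We close this gap. We prove that $\Omega(n\sqrt\kappa\log(1/\epsilon))$ adaptive linear measurements are necessary to solve a positive-definite system, with no assumption on how the algorithm chooses, stores or processes them. We deduce tight bounds for (1) with and without strong convexity, and for coordinate and derivative-free minimisation of quadratics. To our knowledge, these are the first tight bounds in any of these models that hold for all randomised algorithms.

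**Roadmap.** Section 2 defines the model and states the results, and Section 3 compares them with earlier work. Section 4 introduces the random instance and the tools we need. Section 5 proves a general limit on the progress of any algorithm. Section 6 applies it to specific problems.

## 2 Model and Main Results

Let $\mathcal S$ be the space of real symmetric $n\times n$ matrices with inner product $\langle Q,K\rangle=\operatorname{tr}(QK)$.

**Definition 1.** A *measurement algorithm* with budget $T$ accesses an unknown $K\in\mathcal S$ in $T$ steps. At step $t$ it chooses $Q_t\in\mathcal S$ and receives the real number $\langle Q_t,K\rangle$. It then returns a vector. Its choices and its output are arbitrary measurable functions of the earlier answers and of private randomness.

**Definition 2.** A *vector method* for (1) knows the labels and all problem parameters, and initially holds the vectors $a_1,\dots,a_n$. It may form linear combinations of the vectors it holds, with coefficients of its choice, and may request the inner product of any two of them. It returns one of its vectors. Its *budget* is the largest number of inner products it requests. Storage, randomness, linear combinations and scalar computations are free.

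**Proposition 1.** *A vector method with budget $T$ is a measurement algorithm with budget $T$ for $AA^\top$. If it returns $A^\top w$, then the measurement algorithm can return $w$.*

*Proof.* Every vector held has the form $A^\top u$ with $u$ known, and $\langle A^\top u,A^\top u'\rangle=\langle\frac12(uu'^\top+u'u^\top),AA^\top\rangle$. ∎

A component gradient of (1) costs one inner product, and the proximal operator of the regulariser is a rescaling. Hence SVRG, SAGA, SARAH, SARGE, Katyusha and the accelerated methods of [9], started at the origin, are vector methods.

In the following theorems, $C$ and $c$ are positive absolute constants and $e$ is the first standard basis vector. We write $x^*$ for a minimiser of $F$.

**Theorem 2 (Linear Systems).** *Let $\kappa\ge C$, $\epsilon\in(0,1/50]$ and $n\ge C\kappa^7/\epsilon$. Suppose a measurement algorithm with budget $T$ returns $\hat x$ satisfying*

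$$
\mathbb E\|\hat x-K^{-1}e\|^2\le\epsilon\|K^{-1}e\|^2
$$

*for every $K\in\mathcal S$ with $I\preceq K\preceq\kappa I$. Then*

$$
T\ge c\,n\sqrt\kappa\,\log(1/\epsilon).
$$

**Theorem 3 (Least Squares With Strong Convexity).** *Let $\mu>0$ and $N=\kappa/n$. Assume $N\ge C$, $\epsilon\in(0,1/N]$ and $n\ge CN^7/\epsilon$. Suppose a vector method with budget $T$ satisfies*

$$
\mathbb EF(\hat x)-F(x^*)\le\epsilon\,\big(F(0)-F(x^*)\big)
$$

*on every instance of (1) with $d=n$ and $\|a_i\|^2\le L$. Then*

$$
T\ge c\sqrt{n\kappa}\,\log(1/\epsilon).
$$

**Theorem 4 (Least Squares Without Strong Convexity).** *Let $\mu=0$ and $N=LR^2/(n\epsilon)$. Assume $N\ge C$ and $n\ge CN^7$. Suppose a vector method with budget $T$ satisfies $\mathbb EF(\hat x)-F(x^*)\le\epsilon$ on every instance of (1) with $d=n$, $\|a_i\|^2\le L$ and $\|x^*\|\le R$. Then*

$$
T\ge c\sqrt{nLR^2/\epsilon}.
$$

**Remark 1.** All three bounds are attained up to constants. Chebyshev iteration matches Theorem 2, since a matrix–vector product consists of $n$ measurements. Katyusha [3] matches Theorem 3. VRADA [27] uses $\mathcal O(n\log\log n+\sqrt{nLR^2/\epsilon})$ component gradients, which matches Theorem 4 when $N\ge(\log\log n)^2$. In particular, no gradient estimator assembled from vector operations can improve on the factor $\sqrt n$, even for ridge regression.

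**Remark 2.** Some lower bound on $n$ is necessary, because $n(n+1)/2$ measurements determine $K$. We have not optimised the exponent $7$. Definition 2 excludes operations on individual coordinates of the rows, such as sparse updates, sketches of the feature space and fast matrix multiplication. Theorems 3 and 4 make no claim about algorithms that use them.

The proofs follow the conditional mean $m_t$ of the solution of a Gaussian random system, given the first $t$ answers. We may assume the measurements are orthonormal. Measuring $Q$ then moves $m_t$ by approximately $\rho\,Qm_t$ times a Gaussian variable of variance $2/n$, where $1-\rho$ is of order $\kappa^{-1/2}$.

By Bessel's inequality, all measurements together can extract at most about $\rho^2\|m_t\|^2$ of variance from the vector $m_t$. Almost all of this allowance has already been spent in building $m_t$. The unspent part turns out to be $(1-\rho^2)$ times the remaining error. We show that the next $n/8$ measurements gain at most a constant multiple of this unspent part, however adaptively they are chosen. The error therefore decays no faster than $\exp(-\mathcal O(T/(n\sqrt\kappa)))$.

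## 3 Related Work

Lower bounds for finite sums were proved by Agarwal and Bottou [2] for deterministic algorithms, by Lan and Zhou [14] under a span assumption, and by Woodworth and Srebro [28] for all randomised algorithms. Arjevani and Shamir [4] treat oblivious linear iterative methods, including dual coordinate methods. Lee and Sidford [15] show that accelerated coordinate descent is optimal within a restricted class of coordinate methods. The results that cover linear models or single coordinates restrict the form of the iterates. Sharan, Sidford and Valiant [24] instead study regression under a limit on memory. We impose neither restriction.

The closest work concerns matrix–vector products. Simchowitz [25], building on Simchowitz, El Alaoui and Recht [26], proved a $\sqrt\kappa$ lower bound for randomised quadratic minimisation. They use a Wigner matrix with a rank-one perturbation, and our instances are of the same type. Braverman, Hazan, Simchowitz and Woodworth [6] treat condition numbers polynomial in the dimension. Dereziński, Epperly and Meyer [8] obtain the tight joint dependence on $\kappa$ and $\epsilon$, and Shamir [23] gives a short proof. In its range of parameters, Theorem 2 implies the $\sqrt\kappa\log(1/\epsilon)$ matrix–vector bound for expected error.

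The converse implication is not available. Matrix–vector arguments use the fact that each query reveals the matrix along one whole direction. A measurement algorithm can spread the cost of one product over $n$ adaptive steps in unrelated directions, and it can use measurements of any rank. Scalar queries have been studied for other tasks, including matrix and graph properties [21], testing positive semidefiniteness [16], and the number of adaptive rounds needed for low-rank recovery [13].

Our tools are classical. Following a conditional mean as Gaussian observations accumulate is in the spirit of Eldan's stochastic localisation [10]. The resolvent identities in Appendix A are standard in random matrix theory [20]. The rank-one correction in Section 6 plays the role of the modified corner entry in Nesterov's worst-case quadratics [17]. The new step is the accounting argument in Lemmas 11 and 12.

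## 4 Preliminaries

Throughout Sections 4–6, fix real numbers $k\ge1280$ and $\epsilon\in(0,\exp(-1)]$, and assume

$$
n\ge C_0k^{14}/\epsilon,\qquad T:=\Big\lfloor\frac{nk\log(1/\epsilon)}{1280}\Big\rfloor. \tag{2}
$$

Here $C_0$ is a sufficiently large absolute constant. Constants hidden in $\mathcal O(\cdot)$ are absolute and do not depend on $C_0$. Note that $n\le T\le n(n+1)/2$.

We begin with a form of Bessel's inequality. For any orthonormal basis of $\mathcal S$ and any square matrix $B$,

$$
\sum_Q QBQ=\tfrac12\big(\operatorname{tr}(B)I+B^\top\big). \tag{3}
$$

The sum does not depend on the basis, and the identity is immediate in the standard one.

**Lemma 5.** *Let $Q_1,\dots,Q_t\in\mathcal S$ be orthonormal. For every matrix $H$ and vector $u$,*

$$
\sum_{s\le t}\|Q_su\|^2\le\frac{n+1}2\|u\|^2,\qquad\sum_{s\le t}\|HQ_su\|^2\le\|H\|_F^2\|u\|^2 .
$$

*Proof.* Extend the family to a basis. By (3) with $B=uu^\top$, the full sum of $\|HQu\|^2$ equals $\frac12(\|H\|_F^2\|u\|^2+\|Hu\|^2)$. Both claims follow. ∎

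Let $W$ be the centred Gaussian element of $\mathcal S$ with $\operatorname{Var}\langle Q,W\rangle=\frac2n\|Q\|_F^2$. This is the Gaussian orthogonal ensemble, scaled so that its spectrum approaches $[-2,2]$.

Consider a deterministic algorithm that measures $W$. By Gram–Schmidt, we may assume that its measurements $Q_1,\dots,Q_T$ are orthonormal. If it makes a redundant measurement or stops early, we supply new orthonormal directions, which only adds information. Let $\mathbb E_t$ denote expectation conditioned on the first $t$ answers, and let $\partial_Q$ denote the derivative with respect to $W$ in direction $Q$.

**Lemma 6.** *Let $\Phi$ be a continuously differentiable map from $\mathcal S$ to a Euclidean space, and suppose $\Phi$ is $\Lambda$-Lipschitz for the Frobenius norm. Then*

$$
\mathbb E\|\mathbb E_t\Phi(W)-\mathbb E_{t-1}\Phi(W)\|^2\le\frac2n\,\mathbb E\big\|\mathbb E_t[\partial_{Q_t}\Phi(W)]\big\|^2 .
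$$

*If $\Phi$ is scalar, its variance conditioned on the first $t$ answers is at most $2\Lambda^2/n$.*

*Proof.* By induction on $t$, conditioned on the first $t-1$ answers, the component of $W$ orthogonal to $Q_1,\dots,Q_{t-1}$ is a centred isotropic Gaussian with variance $2/n$ in each direction. The matrix $Q_t$ is determined by these answers. Hence $\xi=\langle Q_t,W\rangle$ is conditionally $N(0,2/n)$ and independent of the component orthogonal to $Q_1,\dots,Q_t$, which continues the induction.

As a function of $\xi$, the vector $\mathbb E_t\Phi(W)$ has derivative $\mathbb E_t[\partial_{Q_t}\Phi(W)]$. Both claims now follow from the Gaussian Poincaré inequality $\operatorname{Var}\phi(\gamma)\le\mathbb E\|\nabla\phi(\gamma)\|^2$ for standard Gaussian $\gamma$ [5, Ch. 3]. ∎

We now define the random instance. Set

$$
\rho=1-\frac1k,\qquad z=\rho+\frac1\rho,\qquad\delta=z-2=\frac1{k(k-1)},\qquad\ell=\frac4\delta\le4k^2 .
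$$

The system of interest is $(zI-W)v=e$. It is well behaved on the event

$$
\mathcal E=\big\{\lambda_{\max}(W+ee^\top)\le2+\delta/2,\ \ \lambda_{\min}(W)\ge-3\big\}.
$$

On $\mathcal E$, both $zI-W$ and $zI-W-ee^\top$ have spectrum in $[\delta/2,6]$.

To have a solution defined everywhere, let $s_0=2+\delta/2$ and

$$
h(s)=\begin{cases}1/(z-s),&s\le s_0,\\ \ell-\frac\ell2\exp\big(-\frac\ell2(s-s_0)\big),&s>s_0,\end{cases}\qquad G=h(W),\qquad v=Ge .
$$

The function $h$ is continuously differentiable, with $0<h\le\ell$ and $|h'|\le\ell^2$. In an eigenbasis of $W$, the derivative $\partial_QG$ multiplies the entries of $Q$ by divided differences of $h$ [11, Ch. V]. Therefore

$$
\|G\|\le\ell,\qquad\|\partial_QG\|_F\le\ell^2\|Q\|_F\quad\text{everywhere}, \tag{4}
$$

$$
G=(zI-W)^{-1},\qquad\partial_QG=GQG\quad\text{on }\mathcal E. \tag{5}
$$

By orthogonal invariance, $\mathbb EG=\bar gI$ for a scalar $\bar g$. The next two lemmas are proved in Appendix A.

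**Lemma 7.** $\mathbb P(\mathcal E^c)\le2\exp(-n^{5/7}/64)$.

**Lemma 8.** *We have*

$$
\bar g=\rho+\mathcal O(k^5/n),\qquad\mathbb E\|v\|^2=\frac{\rho^2}{1-\rho^2}+\mathcal O(k^9/n).
$$

*In particular, $\mathbb E\|v\|^2\le k$ and $\mathbb E\|v\|^2-\bar g^2\ge k/4$.*

## 5 The Lower-Bound Framework

Define

$$
m_t=\mathbb E_tv,\qquad G_t=\mathbb E_tG,\qquad V_t=\mathbb E\|v-m_t\|^2 .
$$

Thus $V_t$ is the smallest mean-squared error achievable after $t$ measurements. Since $m_t$ is a martingale, for $\sigma\le\tau$ we have

$$
V_\sigma-V_\tau=\mathbb E\|m_\tau-m_\sigma\|^2=\sum_{t=\sigma+1}^\tau\mathbb E\|m_t-m_{t-1}\|^2,\qquad V_\tau=\mathbb E\|v\|^2-\mathbb E\|m_\tau\|^2. \tag{6}
$$

On $\mathcal E$, the derivative of $v$ in direction $Q$ is $GQv$. The first two lemmas allow us to replace its conditional mean by $\rho\,Qm_\tau$.

**Lemma 9 (Resolvent Bound).** *For $\tau\le T$, we have $\mathbb E\|G_\tau-\rho I\|_F^2=\mathcal O(k^8T/n)$.*

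*Proof.* By Lemma 6 and (4), each increment of the martingale $G_t$ has mean squared Frobenius norm at most $2\ell^4/n$. Hence

$$
\mathbb E\|G_\tau-\rho I\|_F^2\le\frac{2\ell^4T}n+n(\bar g-\rho)^2 .
$$

The last term is $\mathcal O(k^{10}/n)$ by Lemma 8, and $T\ge k^2$. ∎

**Lemma 10 (Covariance Bound).** *If $Q\in\mathcal S$ is determined by the first $\tau$ answers and $\|Q\|_F=1$, then*

$$
\big\|\mathbb E_\tau[GQv]-G_\tau Qm_\tau\big\|^2\le2\ell^6/n .
$$

*Proof.* Condition on the first $\tau$ answers and fix a unit vector $u$. Put $p=(G-G_\tau)u$ and $q=v-m_\tau$. Then

$$
u^\top\big(\mathbb E_\tau[GQv]-G_\tau Qm_\tau\big)=\mathbb E_\tau[p^\top Qq]\le\big\|\mathbb E_\tau[pq^\top]\big\|_F .
$$

For every unit vector $u'$, the function $u'^\top Gu$ is $\ell^2$-Lipschitz in $W$. Lemma 6 gives $\mathbb E_\tau\langle u',p\rangle^2\le2\ell^4/n$. By Cauchy–Schwarz, the $j$th column of $\mathbb E_\tau[pq^\top]$ therefore has squared norm at most $(2\ell^4/n)\,\mathbb E_\tau q_j^2$. Sum over $j$ and use $\mathbb E_\tau\|q\|^2\le\mathbb E_\tau\|v\|^2\le\ell^2$. ∎

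The next lemma bounds the progress over an interval using only the conditional mean at its end. Having a single vector in every term is what allows us to apply Bessel's inequality.

**Lemma 11 (Progress Bound).** *There is an absolute constant $C_1\ge1$ such that, with $\eta=C_1k^6\sqrt T/n$ and for all $0\le\sigma\le\tau\le T$,*

$$
\sqrt{V_\sigma-V_\tau}\le\rho\Big(\frac2n\sum_{t=\sigma+1}^\tau\mathbb E\|Q_tm_\tau\|^2\Big)^{1/2}+\eta .
$$

*Proof.* We use (6), Lemma 6, and then Jensen's inequality with $\mathbb E_t=\mathbb E_t\mathbb E_\tau$:

$$
V_\sigma-V_\tau\le\frac2n\sum_{t=\sigma+1}^\tau\mathbb E\|\mathbb E_t[\partial_{Q_t}v]\|^2\le\frac2n\sum_{t=\sigma+1}^\tau\mathbb E\|\mathbb E_\tau[\partial_{Q_t}v]\|^2 .
$$

Write $\mathbb E_\tau[\partial_{Q_t}v]=\rho\,Q_tm_\tau+r_t^{(1)}+r_t^{(2)}+r_t^{(3)}$, where

$$
\begin{aligned}
r_t^{(1)}&=(G_\tau-\rho I)Q_tm_\tau,\\
r_t^{(2)}&=\mathbb E_\tau[GQ_tv]-G_\tau Q_tm_\tau,\\
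r_t^{(3)}&=\mathbb E_\tau[\partial_{Q_t}v-GQ_tv].
\end{aligned}
$$

We bound the three remainders in turn. Lemma 5, applied for each outcome, and Lemma 9 give

$$
\frac2n\sum_t\mathbb E\|r_t^{(1)}\|^2\le\frac{2\ell^2}n\,\mathbb E\|G_\tau-\rho I\|_F^2=\mathcal O(k^{12}T/n^2).
$$

Since $Q_t$ is determined by the first $\tau$ answers, Lemma 10 gives

$$
\frac2n\sum_t\mathbb E\|r_t^{(2)}\|^2\le\frac{4\ell^6T}{n^2}=\mathcal O(k^{12}T/n^2).
$$

The vector $\partial_{Q_t}v-GQ_tv$ vanishes on $\mathcal E$ by (5), and its norm is always at most $2\ell^2$ by (4). Lemma 7 then gives

$$
\frac2n\sum_t\mathbb E\|r_t^{(3)}\|^2\le\frac{8\ell^4T}n\,\mathbb P(\mathcal E^c)=\mathcal O(k^8T/n^2).
$$

Minkowski's inequality completes the proof. ∎

From (2), we have

$$
\frac{k^6}{\sqrt n}\le\eta,\qquad\eta\sqrt k=\mathcal O\Big(\sqrt{\epsilon\log(1/\epsilon)/C_0}\Big). \tag{7}
$$

In particular, $\eta\le1$. We now apply Lemma 11 twice, once to the past and once to the near future.

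**Lemma 12 (One-Window Progress).** *If $0\le\tau\le\tau'\le T$ and $\tau'-\tau\le n/8$, then*

$$
V_{\tau'}\ge\Big(1-\frac{16}k\Big)V_\tau-\mathcal O(\eta\sqrt k).
$$

*Proof.* Let $S=\mathbb E\|m_\tau\|^2$, so that $S\le k$. Define

$$
P=\frac2n\sum_{t=1}^\tau\mathbb E\|Q_tm_\tau\|^2,\qquad U=\frac2n\sum_{t=\tau+1}^{\tau'}\mathbb E\|Q_tm_\tau\|^2 .
$$

The matrices $Q_1,\dots,Q_{\tau'}$ are orthonormal for every outcome, so Lemma 5 gives

$$
P+U\le(1+1/n)S. \tag{8}
$$

We first show that $P$ uses up most of this allowance. We have $m_0=\bar ge$, so $V_0-V_\tau=S-\bar g^2$. Lemma 11 on the interval from $0$ to $\tau$ gives $\rho\sqrt P\ge\sqrt{S-\bar g^2}-\eta$. Hence

$$
\rho^2P\ge S-\bar g^2-2\eta\sqrt k. \tag{9}
$$

If $\sqrt{S-\bar g^2}<\eta$, the right side of (9) is non-positive, so (9) holds in that case too.

Combining (8) and (9), and substituting $S=\mathbb E\|v\|^2-V_\tau$, we obtain

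$$
\begin{aligned}
\rho^2U&\le\bar g^2-(1-\rho^2)S+\frac kn+2\eta\sqrt k\\
&=(1-\rho^2)V_\tau+\Big[\bar g^2-(1-\rho^2)\mathbb E\|v\|^2\Big]+\frac kn+2\eta\sqrt k .
\end{aligned}
$$

The bracket is $\mathcal O(k^8/n)$ by Lemma 8, and this is $\mathcal O(\eta)$ by (7). Since $1-\rho^2\le2/k$,

$$
\rho^2U\le\frac2kV_\tau+\mathcal O(\eta\sqrt k). \tag{10}
$$

Next, let $D=V_\tau-V_{\tau'}=\mathbb E\|m_{\tau'}-m_\tau\|^2$. Apply Lemma 11 on the interval from $\tau$ to $\tau'$, and split $m_{\tau'}=m_\tau+(m_{\tau'}-m_\tau)$. Each $Q_t$ has operator norm at most one, so

$$
\sqrt D\le\rho\sqrt U+\sqrt{\frac{2(\tau'-\tau)}n}\,\sqrt D+\eta\le\rho\sqrt U+\frac12\sqrt D+\eta .
$$

Therefore $D\le8\rho^2U+8\eta^2$. The claim follows from (10) and $\eta\le1$. ∎

**Proposition 13.** *Under (2), the output $y$ of any measurement algorithm for $W$ with budget at most $T$ satisfies*

$$
\mathbb E\|y-v\|^2\ge k\epsilon^{1/4}/8 .
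$$

*Proof.* Conditioning on the private randomness, we may assume the algorithm is deterministic. Then $\mathbb E\|y-v\|^2\ge V_T$.

Divide the $T$ steps into at most $10T/n$ windows, each of length at most $n/8$. We have $V_0\ge k/4$ by Lemma 8, and $1-16/k\ge\exp(-32/k)$. Iterating Lemma 12 and summing the geometric series of errors gives

$$
V_T\ge\frac k4\exp\Big(-\frac{320T}{nk}\Big)-k\cdot\mathcal O(\eta\sqrt k).
$$

The first term is at least $k\epsilon^{1/4}/4$ by (2). By (7), the second is at most $k\epsilon^{1/4}/8$ when $C_0$ is large. ∎

**Proof of Theorem 2.** Choose $k$ with $12k(k-1)=\kappa$. For large $C$, the assumptions of this section hold. Let $K=\frac2\delta(zI-W)$. On $\mathcal E$, we have $I\preceq K\preceq\kappa I$ and $K^{-1}e=\frac\delta2v$.

Suppose the algorithm has budget at most the value $T$ in (2). Run it on $K$ whether or not $\mathcal E$ occurs. Each measurement of $K$ is computable from one measurement of $W$. Let $y$ be the projection of $\frac2\delta\hat x$ onto the centred ball of radius $\ell$, which always contains $v$. The assumed guarantee and Lemmas 7 and 8 give

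$$
\mathbb E\|y-v\|^2\le\epsilon\,\mathbb E\|v\|^2+4\ell^2\,\mathbb P(\mathcal E^c)\le2\epsilon k .
$$

For $\epsilon\le1/50$, this is smaller than $k\epsilon^{1/4}/8$, contradicting Proposition 13. The budget therefore exceeds $nk\log(1/\epsilon)/1280$, and $k\ge\sqrt{\kappa/12}$. ∎

## 6 Lower Bounds for Specific Problems

We begin with coordinate and derivative-free methods, for which Theorem 2 applies directly.

**Corollary 14 (Coordinate and Derivative-Free Methods).** *Let $\kappa,\epsilon,n$ be as in Theorem 2. Consider minimising $f(x)=\frac12x^\top Kx-b^\top x$ over $\mathbb R^n$, where $I\preceq K\preceq\kappa I$. For each of the following oracles, the number of queries that a randomised algorithm needs to guarantee $\mathbb E\|\hat x-x^*\|^2\le\epsilon\|x^*\|^2$ is $\Theta(n\sqrt\kappa\log(1/\epsilon))$:*

1. *one partial derivative of $f$ at a chosen point;*
2. *one directional derivative of $f$ at a chosen point;*
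3. *the exact value of $f$ at a chosen point.*

*Proof.* With $b=e$ known, each query is one linear measurement of $K$, so Theorem 2 gives the lower bound. A full gradient costs $n$ derivative queries, or $2n$ values, since central differences are exact for quadratics. Chebyshev iteration started at the origin reaches the required accuracy with $\mathcal O(\sqrt\kappa\log(1/\epsilon))$ gradients [22, Ch. 12]. ∎

For least squares, we use the matrix $zI-W-ee^\top$. The rank-one term changes the solution only by a scalar factor. It also keeps $\|x^*\|^2$ small relative to the unavoidable error, which is needed for Theorem 4.

**Lemma 15.** *Assume (2), and let $\lambda\in\{0,\delta/4\}$. For every vector method with budget at most $T$, there is an instance of (1) with $d=n$, $\mu=\lambda/n$, label vector $e$, $\|a_i\|^2\le6$ and $\|x^*\|^2\le2k$ on which*

$$
\mathbb EF(\hat x)-F(x^*)\ge\frac{\epsilon^{1/4}}{512\,nk}.
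$$

*Proof.* Let

$$
M=zI-W-ee^\top,\qquad\theta=1-\langle e,v\rangle,\qquad\mathcal G=\mathcal E\cap\{\theta\ge1/(2k)\}.
$$

By Lemma 6 with $t=0$ and Lemma 8,

$$
\mathbb E(\theta-1/k)^2\le\frac{2\ell^4}n+(\bar g-\rho)^2=\mathcal O(k^8/n). \tag{11}
$$

Markov's inequality and Lemma 7 then give $\mathbb P(\mathcal G^c)=\mathcal O(k^{10}/n)$.

On $\mathcal G$, take $A=(M-\lambda I)^{1/2}$. Its rows satisfy $\|a_i\|^2=M_{ii}-\lambda\le6$. Since $Mv=\theta e$, the vector $\alpha=M^{-1}e$ equals $v/\theta$, and $\|\alpha\|\le2/\delta\le\ell$. The minimiser of $F$ is $x^*=A^\top\alpha$, and

$$
\|x^*\|^2\le\alpha^\top M\alpha=\frac{1-\theta}\theta\le2k .
$$

So the instance has the stated properties. Moreover, for every $w\in\mathbb R^n$,

$$
n\big(F(A^\top w)-F(x^*)\big)=\frac12(w-\alpha)^\top(M-\lambda I)M(w-\alpha)\ge\frac{\delta^2}{16}\|w-\alpha\|^2. \tag{12}
$$

By Proposition 1, the method is a measurement algorithm for $M-\lambda I$, and hence for $W$. Off $\mathcal G$, we answer its requests by the same formula and let it stop arbitrarily within its budget. Let $w$ be the coefficient vector of its output, and let $y$ be the projection of $w/k$ onto the centred ball of radius $\ell$. On $\mathcal G$,

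$$
\|y-v\|\le\|w/k-\theta\alpha\|\le\frac1k\|w-\alpha\|+\ell\,|\theta-1/k| .
$$

Off $\mathcal G$, we have $\|y-v\|\le2\ell$. Proposition 13 and (11) give

$$
\frac{k\epsilon^{1/4}}8\le\frac2{k^2}\,\mathbb E\big[\mathbf 1_{\mathcal G}\|w-\alpha\|^2\big]+\mathcal O(k^{14}/n).
$$

By (2), the last term is at most $k\epsilon^{1/4}/16$ when $C_0$ is large. Thus $\mathbb E[\mathbf 1_{\mathcal G}\|w-\alpha\|^2]\ge k^3\epsilon^{1/4}/32$. Together with (12) and $\delta\ge k^{-2}$, this yields

$$
\mathbb E\big[\mathbf 1_{\mathcal G}\big(F(\hat x)-F(x^*)\big)\big]\ge\frac{\epsilon^{1/4}}{512\,nk}.
$$

Some matrix $W$ in $\mathcal G$ therefore gives at least this expected suboptimality. ∎

**Proof of Theorem 3.** Multiplying the rows by a scalar $t$ and $\mu$ by $t^2$ only rescales the variable $x$. We may therefore assume $L=6$. Choose $k$ with $24k(k-1)=N$ and take $\lambda=\delta/4$. Then $\mu=\lambda/n$ gives condition number $24n/\delta=\kappa$. For large $C$, the assumptions of Section 4 hold.

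Suppose the budget is at most the value $T$ in (2). On the instance of Lemma 15, we have $F(0)-F(x^*)\le F(0)=1/(2n)$. The assumed guarantee then forces $\epsilon^{3/4}\ge1/(256k)$. However, $\epsilon\le1/N\le k^{-2}$ gives $\epsilon^{3/4}\le k^{-3/2}$, a contradiction for large $k$. The budget therefore exceeds $nk\log(1/\epsilon)/1280$, and $nk\ge\sqrt{n\kappa/24}$. ∎

**Proof of Theorem 4.** Apply Lemma 15 with $\lambda=0$, with $k=\sqrt{N/20000}$, and with $\exp(-1)$ in place of its accuracy parameter. For large $C$, the assumptions of Section 4 hold.

Any method with budget at most $nk/1280$ then has expected suboptimality at least $1/(1024nk)$ on some instance with $\|a_i\|^2\le6$ and $\|x^*\|^2\le2k$. Rescaling the rows and labels turns these two bounds into $L$ and $R^2$, and multiplies $F$ by $LR^2/(12k)$. The suboptimality becomes at least

$$
\frac{LR^2}{12288\,nk^2}>\epsilon .
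$$

The budget must therefore exceed $nk/1280$, which is a constant multiple of $\sqrt{nLR^2/\epsilon}$. ∎

## 7 Conclusion

Oracle lower bounds leave open whether accelerated stochastic methods are optimal for least squares. We have shown that they are, among all methods built from vector operations, in the stated range of parameters. The reason is a general limit on linear measurements: each batch of $n$ measurements can remove only an $\mathcal O(\kappa^{-1/2})$ fraction of the remaining error, up to a term that vanishes with the dimension. The same limit applies to coordinate and derivative-free methods.

Two questions remain. The first is whether the bound $\Omega(\min\{n^2,\ n\sqrt\kappa\log(1/\epsilon)\})$ holds for all $n$, $\kappa$ and $\epsilon$. The second is whether Theorems 3 and 4 extend to methods that also take inner products with explicit vectors of the feature space, since those are not linear measurements of the Gram matrix.

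## References

1. R. J. Adler and J. E. Taylor. *Random Fields and Geometry*. Springer, 2007.
2. A. Agarwal and L. Bottou. A lower bound for the optimization of finite sums. *ICML*, 2015.
3. Z. Allen-Zhu. Katyusha: The first direct acceleration of stochastic gradient methods. *Journal of Machine Learning Research* 18, 2018.
4. Y. Arjevani and O. Shamir. Dimension-free iteration complexity of finite sum optimization problems. *NeurIPS*, 2016.
5. S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
6. M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. *COLT*, 2020.
7. A. Defazio, F. Bach and S. Lacoste-Julien. SAGA: A fast incremental gradient method with support for non-strongly convex composite objectives. *NeurIPS*, 2014.
8. M. Dereziński, E. N. Epperly and R. A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.
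9. D. Driggs, M. J. Ehrhardt and C.-B. Schönlieb. Accelerating variance-reduced stochastic gradient methods. arXiv:1910.09494, 2019.
10. R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geometric and Functional Analysis* 23, 2013.
11. R. Bhatia. *Matrix Analysis*. Springer, 1997.
12. R. Johnson and T. Zhang. Accelerating stochastic gradient descent using predictive variance reduction. *NeurIPS*, 2013.
13. P. Kacham and D. P. Woodruff. Lower bounds on adaptive sensing for matrix recovery. *NeurIPS*, 2023.
14. G. Lan and Y. Zhou. An optimal randomized incremental gradient method. *Mathematical Programming* 171, 2018.
15. Y. T. Lee and A. Sidford. Efficient accelerated coordinate descent methods and faster algorithms for solving linear systems. *FOCS*, 2013.
16. D. Needell, W. Swartworth and D. P. Woodruff. Testing positive semidefiniteness using linear measurements. *FOCS*, 2022.
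17. Y. Nesterov. *Introductory Lectures on Convex Optimization*. Kluwer, 2004.
18. Y. Nesterov. Efficiency of coordinate descent methods on huge-scale optimization problems. *SIAM Journal on Optimization* 22, 2012.
19. Y. Nesterov and V. Spokoiny. Random gradient-free minimization of convex functions. *Foundations of Computational Mathematics* 17, 2017.
20. L. Pastur and M. Shcherbina. *Eigenvalue Distribution of Large Random Matrices*. American Mathematical Society, 2011.
21. C. Rashtchian, D. P. Woodruff and H. Zhu. Vector-matrix-vector queries for solving linear algebra, statistics, and graph problems. *RANDOM*, 2020.
22. Y. Saad. *Iterative Methods for Sparse Linear Systems*, 2nd ed. SIAM, 2003.
23. O. Shamir. A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874, 2026.
24. V. Sharan, A. Sidford and G. Valiant. Memory-sample tradeoffs for linear regression with small error. *STOC*, 2019.
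25. M. Simchowitz. On the randomized complexity of minimizing a convex quadratic function. arXiv:1807.09386, 2018.
26. M. Simchowitz, A. El Alaoui and B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*, 2018.
27. C. Song, Y. Jiang and Y. Ma. Variance reduction via accelerated dual averaging for finite-sum optimization. *NeurIPS*, 2020.
28. B. Woodworth and N. Srebro. Tight complexity bounds for optimizing composite objectives. *NeurIPS*, 2016.

## Appendix A: Two Technical Lemmas

**Proof of Lemma 7.** We use the Sudakov–Fernique inequality [1, Thm. 2.2.3]. It states that if two bounded Gaussian processes have the same mean function and $\mathbb E(X_u-X_{u'})^2\le\mathbb E(Y_u-Y_{u'})^2$ for all $u,u'$, then $\mathbb E\sup X\le\mathbb E\sup Y$.

For unit vectors $u$ and a standard Gaussian $\gamma\in\mathbb R^n$, set

$$
X_u=u^\top Wu+\langle u,e\rangle^2,\qquad Y_u=\frac2{\sqrt n}\langle\gamma,u\rangle+\langle u,e\rangle^2 .
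$$

The hypothesis holds because $\frac2n\|uu^\top-u'u'^\top\|_F^2\le\frac4n\|u-u'\|^2$. Write $t=\langle u,e\rangle^2$ and $r^2=\frac1n\sum_{i\ge2}\gamma_i^2$. Then

$$
Y_u\le\frac{2|\gamma_1|}{\sqrt n}+2r\sqrt{1-t}+t\le\frac{2|\gamma_1|}{\sqrt n}+1+r^2 .
$$

Hence $\mathbb E\lambda_{\max}(W+ee^\top)\le2+2/\sqrt n\le2+\delta/4$. The same comparison without the term $\langle u,e\rangle^2$ gives $\mathbb E\lambda_{\max}(-W)\le2$.

Both eigenvalues are $1$-Lipschitz functions of $W$. By Gaussian concentration [5, Ch. 5], each exceeds its mean by $s$ with probability at most $\exp(-ns^2/4)$. Therefore

$$
\mathbb P(\mathcal E^c)\le\exp(-n\delta^2/64)+\exp(-n/4).
$$

The claim follows from $n\delta^2\ge n/k^4\ge n^{5/7}$. ∎

**Proof of Lemma 8.** Let $g_j=\frac1n\operatorname{tr}G^j$, so that $0<g_j\le\ell^j$ and $\bar g=\mathbb Eg_1$. By orthogonal invariance, $\bar s:=\mathbb E\|v\|^2$ equals $\mathbb Eg_2$.

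Gaussian integration by parts gives, for $j=1,2$,

$$
\mathbb E\operatorname{tr}(WG^j)=\frac2n\sum_Q\mathbb E\operatorname{tr}\big(Q\,\partial_Q(G^j)\big),
$$

where $Q$ runs over an orthonormal basis of $\mathcal S$. On $\mathcal E$, we have $WG^j=zG^j-G^{j-1}$, and (3) and (5) give

$$
\sum_Q\operatorname{tr}(Q\,\partial_QG)=\frac12\big(n^2g_1^2+ng_2\big),\qquad\sum_Q\operatorname{tr}\big(Q\,\partial_Q(G^2)\big)=n^2g_1g_2+ng_3 .
$$

Off $\mathcal E$, both sides of each of these identities are bounded by a fixed polynomial in $n$ and $\|W\|$. By Cauchy–Schwarz and Lemma 7, that event contributes $\mathcal O(1/n)$. We obtain

$$
z\bar g-1=\mathbb Eg_1^2+\mathcal O(\ell^2/n),\qquad z\bar s-\bar g=2\,\mathbb E[g_1g_2]+\mathcal O(\ell^3/n).
$$

The function $g_1$ is $(\ell^2/\sqrt n)$-Lipschitz, so $\operatorname{Var}g_1\le2\ell^4/n^2$ by Lemma 6. Consequently,

$$
(\bar g-\rho)(\bar g-1/\rho)=\mathcal O(k^4/n),\qquad(z-2\bar g)\,\bar s=\bar g+\mathcal O(k^8/n). \tag{13}
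$$

Since $1/\rho-\rho\ge2/k$, the first relation places $\bar g$ within $\mathcal O(k^5/n)$ of either $\rho$ or $1/\rho$. The right side of the second relation is then positive. As $\bar s>0$, this forces $\bar g<z/2$, so the nearby root is $\rho$. Substituting back,

$$
\bar s=\frac{\rho+\mathcal O(k^8/n)}{1/\rho-\rho+\mathcal O(k^5/n)}=\frac{\rho^2}{1-\rho^2}+\mathcal O(k^9/n).
$$

Finally, $\rho^2/(1-\rho^2)=(k-1)^2/(2k-1)$ lies in $[k/2-1,\ k/2]$, which gives the last two assertions. ∎
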